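# Uncomputability of Error Exponents with Limited Feedback and of the Mismatch Capacity

Claude

*Autonomous unpublished manuscript*

**Abstract**

Variable-length block codes are studied for discrete memoryless channels whose feedback link has limited capacity. When that capacity is at least the forward capacity $C$, the reliability function is Burnashev's straight line. We show that, for every $\alpha<1$, no algorithm approximates the reliability function to within an additive constant when the link is only guaranteed capacity $\alpha C$. The same holds for decision feedback alone and for every fixed noiseless or noisy link. The forward channels involved have positive rational transition probabilities. The construction also shows that the mismatch capacity of a discrete memoryless channel cannot be computed to within one bit, and hence has no computable single-letter characterization. Both results rest on an additive metric whose near-optimal codes must describe sparse orthogonal maps. These maps encode the permutation tests proved undecidable by Bowen, Chapman, Lubotzky and Vidick.

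## 1 Introduction

Feedback leaves the capacity $C$ of a discrete memoryless channel (DMC) unchanged, as Shannon [22] proved in 1956, but it can greatly improve reliability. Forney [10] found that a large gain is available from *decision feedback*, in which the receiver reports only whether it is ready to decode. Telatar and Gallager [24] later improved his exponent. No matching converse is known for general channels.

With ideal feedback, where the transmitter learns every output, the problem is solved. For DMCs with positive transition probabilities, Burnashev [5] showed that the best exponent of a variable-length block code of rate $R$ is

$$E(R)=D\,(1-R/C), \tag{1}$$

where $D$ is the largest divergence between two rows of the transition matrix. Yamamoto and Itoh [25] attained (1) with a simple two-phase scheme, and Nakiboğlu and Gallager [18] found its counterpart under cost constraints. Building on Sahai and Şimşek [20], the latter authors also observed that a noiseless feedback link of capacity $C$ is as good as an ideal one. For weaker links there are achievable exponents, notably those of Draper and Sahai [8], but there has been no general formula.

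Our first result is that no computable formula exists. For any $\alpha<1$, approximating the reliability function with a feedback link of capacity at least $\alpha C$ is as hard as the halting problem (Theorem 4). This is also true for Forney's problem and for any fixed noisy link. The feedback requirement in [18] thus marks the boundary between a closed formula and no algorithm at all.

Our second result concerns the *mismatch capacity*, the largest rate achievable when the decoder must use a prescribed additive metric. Characterizing it is a long-standing open problem, surveyed in [21]. Csiszár and Körner [6] and Hui [12] gave the basic lower bound. Csiszár and Narayan [7] showed that it is not tight and proposed a multi-letter version, and Lapidoth [15] improved it by multiuser coding. Single-letter upper bounds are due to Kangarshahi and Guillén i Fàbregas [14] and Somekh-Baruch [23]. We show that the mismatch capacity cannot be approximated to within one bit, even for noiseless channels with integer metrics (Theorem 5).

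Earlier uncomputability results have different sources. Elkouss and Pérez-García [9] and Majumdar [17] exploit channel memory, and Li [16] treats exact solvability in network coding. Boche and Deppe [2] show that the ordinary reliability function is not a computable function of a channel specified by computable reals, a conclusion that also applies to the sphere-packing bound. Here the channel is memoryless, has one sender and one receiver, and is given by finitely many rational numbers.

The undecidability that we use comes from the refutation of the Aldous–Lyons conjecture by Bowen, Chapman, Lubotzky and Vidick [3, 4], which builds on $\mathrm{MIP}^*=\mathrm{RE}$ [13]. They show that one cannot decide whether finite permutations can pass a given local test. Our contribution is a metric that forces any good code to contain such permutations.

Section 2 builds a metric and a channel from a Turing machine, and constructs good codes when the machine halts. Section 3 shows that no comparable codes exist when it does not halt. Section 4 treats mismatched decoding. The lemmas are proved in the appendix. Logarithms are to base 2.

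## 2 Achievability: Codes from a halting machine

### 2.1 Forward and feedback channel models

The forward channel is a DMC $W$. After each channel use, the receiver sends one of $Z$ symbols over a noiseless feedback link. The message $\theta$ is uniform on $\{1,\dots,M\}$. The input at time $t$ is a function of $\theta$ and the earlier feedback symbols, and the feedback symbol at time $t$ is a function of the outputs $Y^t$.

The receiver decodes at a stopping time $\tau$ of the outputs, and the transmitter is told when this happens. All of these rules may depend on a shared random variable $U$ independent of $\theta$. We take the rules to be defined at all times, including after $\tau$. The case $Z=1$ is decision feedback, called stop feedback in [19].

Write $\overline\tau=\mathbf E[\tau]$ and let $P_e$ be the error probability. The reliability function $E(R,Z)$ is the supremum of all $E$ for which there are codes with arbitrarily large $\overline\tau$ satisfying

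$$\log M\ge R\overline\tau,\qquad P_e\le 2^{-E\overline\tau}.$$

### 2.2 Tests on permutations

An *action* of a finite set of generators assigns to each generator $g$ a permutation $\sigma_g$ of one finite nonempty set of points. Each word $w$ of the free group then has a permutation $\sigma_w$, with $\sigma_{ww'}=\sigma_w\sigma_{w'}$. The empty word is $e$. We use the following result.

**Fact** ([3, 4]) *There is an algorithm that maps each Turing machine to a finite set $\mathcal S_0$ of generators, a finite set $\mathcal K_0$ of words, a family $\mathcal D$ of subsets of $\mathcal K_0$, and a rational $\lambda>0$, with the following properties. If the machine halts, then some action satisfies*

$$\{w\in\mathcal K_0:\sigma_wt=t\}\in\mathcal D \tag{2}$$

*at every point $t$. If it does not halt, then in every action (2) fails on at least a fraction $\lambda$ of the points.*

This is Theorem 1.1 of [4] combined with the reduction from tailored games to subgroup tests in [3, Main Theorem II], whose loss in soundness is explicit. A test in [3] is a distribution on finitely many conditions of the form (2). We have taken the conjunction of those with positive probability. If $\mathcal D$ is empty the machine is known not to halt, so we assume that $\mathcal D$ is nonempty.

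It is convenient to separate the equalities in a test from its inequalities.

**Lemma 1** *From a Turing machine one can compute generators $\mathcal S$, a subset $\mathcal J\subseteq\mathcal S$, a finite set $\mathcal K$ of words, a nonempty family $\mathcal U$ of equivalence relations on $\mathcal K$, and a rational $\lambda>0$, as follows. The set $\mathcal K$ contains $e$, the generators, and all suffixes of its reduced words. Any equivalence relation containing a member of $\mathcal U$ is in $\mathcal U$.*

*Say that a point $t$ passes if $\sigma_jt\ne t$ for all $j\in\mathcal J$ and the relation $\{(w,w'):\sigma_wt=\sigma_{w'}t\}$ is in $\mathcal U$. Then:*

- *If the machine halts, there is an action in which every point passes and each $\sigma_j$, $j\in\mathcal J$, is an involution.*
- *If it does not halt, at least a fraction $\lambda$ of the points fail in every action.*

### 2.3 Fixed-length block codes for a signed metric

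Introduce a set $\mathcal F$ of distinct *labels*. It has two labels $f,f'$ for each pair $(g,w)$ with $g\in\mathcal S$ and $w,gw\in\mathcal K$. It has one label $f$ for each $j\in\mathcal J$. It also has $\lceil2\log|\mathcal K|\rceil$ *name labels*.

Let $\Omega$ be the set of all assignments of $\pm1$ to variables $p_w,q_w$ and $c_f$, where $w\in\mathcal K$ and $f\in\mathcal F$.

Next consider assignments of $\pm1$ to variables $p_w,q_w$ and $c_{w,f}$. In such an assignment, the *name* of $w$ is the vector of the $c_{w,f}$ with $f$ a name label. Let $\Xi$ be the set of assignments for which the relation "$w$ and $w'$ have the same name" is in $\mathcal U$. The set $\Xi$ is nonempty, since all names may be equal.

Define feature maps $\phi:\Omega\to\mathbb R^\nu$ and $\psi:\Xi\to\mathbb R^\nu$ by the table below, with the convention $c_0=c_{w,0}=1$.

| Feature | $\phi$ | $\psi$ |
|---|---|---|
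| a tag of $w$ | $q_w$ | $q_w$ |
| a tag of $w$, for each $f\in\mathcal F\cup\{0\}$ | $p_wc_f$ | $p_wc_{w,f}$ |
| a tag of $w$, for each $f\in\mathcal F\cup\{0\}$ | $p_wq_wc_f$ | $p_wq_wc_{w,f}$ |
| first link of $(g,w)$ | $c_f$ | $(c_{w,f}+c_{gw,f'})/\sqrt2$ |
| second link of $(g,w)$ | $c_{f'}$ | $(c_{e,f}-c_{g,f'})/\sqrt2$ |
| link of $j\in\mathcal J$ | $c_f$ | $(c_{e,f}+c_{j,f})/\sqrt2$ |

In the last three rows, $f$ and $f'$ are the labels belonging to $(g,w)$ or to $j$. The coordinates of $\phi$ are distinct nonconstant monomials. Under the uniform distribution they are therefore orthonormal and have mean zero.

Give each link the weight $\gamma_i=1$, and give the tags distinct integer weights $\gamma_i\ge2$.

For even $N$, consider sequences $x=(\omega_t,\xi_t)_{t=1}^N$ in $(\Omega\times\Xi)^N$. We call the indices $t$ *sites*. To $x$ we attach the vectors $u=(\phi(\omega_t))_t$ and $a=(\psi(\xi_t))_t$ in $\mathbb R^{N\nu}$. Let $A$ be the antisymmetric matrix given by

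$$u^TAu'=\sum_{t=1}^{N/2}\sum_{i=1}^{\nu}\gamma_i\left(u_{2t-1,i}\,u'_{2t,i}-u_{2t,i}\,u'_{2t-1,i}\right).$$

For a positive even integer $B$, the metric is

$$d(x,x')=B^2\left(u^TAu'-a^TAa'\right)+B\left(\|u-u'\|^2-\|a-a'\|^2\right)+d_H(x,x'), \tag{3}$$

where $d_H$ counts the sites at which $x$ and $x'$ differ. As usual in decoding, the word "metric" implies neither symmetry nor positivity. The function $d$ is integer valued, vanishes when $x=x'$, and is additive over consecutive pairs of sites.

We fix $B$ to be the value given by Theorem 2 below. It is computed from the machine without knowing whether the machine halts.

The first two terms of (3) vanish on any code of the form $a=Ou$, with $O$ orthogonal and commuting with $A$. A passing action provides such a code: site $t$ copies the variables indexed by $w$ from site $\sigma_wt$.

**Lemma 2** *If the machine halts, there is an even $N_0$ such that, for every multiple $N$ of $N_0$, some set of $|\Omega|^N$ sequences satisfies $d(x,x')=d_H(x,x')$ for all its pairs.*

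### 2.4 Fixed-length block codes for a nonnegative distance

Fix a positive integer $\Gamma$ and group $B\Gamma$ sites into one letter. The resulting alphabet is $\mathcal X=(\Omega\times\Xi)^{B\Gamma}$, and $d$ is an additive metric on $\mathcal X^n$. The codes of Lemma 2 have $r=B\Gamma\log|\Omega|$ bits per letter.

We offset the negative values of $d$ by appending two symbols from a large alphabet to each letter. Put

$$T=1+\max_{x,x'\in\mathcal X}|d(x,x')|,\qquad \kappa=\lceil\log|\mathcal X|\rceil,\qquad Q=2^{\kappa T},\qquad \epsilon=1/\kappa,\qquad R_1=\kappa T+r-3.$$

Let $\mathcal V=\mathcal X\times\{1,\dots,Q\}^2$. For distinct letters $v=(x,h_1,h_2)$ and $v'=(x',h_1',h_2')$, define

$$\Delta(v,v')=\max\left\{1,\ T\,\mathbb I_{\{h_1\ne h_1'\}}+T\,\mathbb I_{\{h_2\ne h_2'\}}+d(x,x')\right\}. \tag{4}$$

Set $\Delta(v,v)=0$, let $\Delta_{\max}$ be the largest value of $\Delta$ on letters, and extend $\Delta$ additively to $\mathcal V^n$. A Gilbert–Varshamov argument gives the next lemma.

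**Lemma 3** *If the machine halts, then for every multiple $n$ of $N_0$ there is a code in $\mathcal V^n$ with at least $2^{nR_1-1}$ words and with $\Delta(v,v')\ge nT$ for all ordered pairs of distinct codewords.*

### 2.5 Variable-length block codes

Let $F\ge1$ be a power of 2 and let $\beta$ be a large integer. The forward channel has inputs $(v,z,b)\in\mathcal V\times\{1,\dots,F\}\times\{0,1\}$ and outputs $(\hat v,\hat z,\hat b)$ in the same set. The three components are corrupted independently:

- each $\hat v\ne v$ has probability $2^{-\beta\Delta(\hat v,v)}$;
- each $\hat z\ne z$ has probability $1/(\beta F)$;
- $\hat b\ne b$ has probability $2^{-\beta^3}$.

The remaining probability goes to the correct symbol. We use this channel at the integer rate

$$R=R_1+\log F-2. \tag{5}$$

Throughout, "for large $\beta$" means for all $\beta$ above a threshold computable from the machine, $\Gamma$ and $F$. For large $\beta$, all transition probabilities are positive and rational. Also $R<C$, because $C\to\log(2F|\mathcal V|)$ as $\beta\to\infty$.

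**Theorem 1** *If the machine halts, then $E(R,F)\ge\beta(T-\epsilon/4)$ for large $\beta$.*

**Proof:** We build an error-and-erasure code of length $n$, where $n$ is a large multiple of $N_0$, with a confirmation phase as in [25]. Let $\ell=\lceil n/\beta\rceil$ and split the message into two parts.

The first part is sent on the component $v$ with the code of Lemma 3. The second part is sent on the component $z$ during the first $n-\ell$ uses. The capacity of this component tends to $\log F$ as $\beta$ grows. We can therefore use an ordinary code with at least $2^{n(\log F-1)}$ words whose maximal error probability vanishes as $n\to\infty$. For $F=1$ this code has a single word.

The receiver feeds back $\hat z$, so the transmitter knows whether the second part is decoded correctly. During the last $\ell$ uses it sends $b=0$ if so and $b=1$ if not. The receiver releases its decision if exactly one codeword lies within Hamming distance $n/\beta$ of $\hat v^n$ and more than half of the last $\ell$ symbols $\hat b$ are 0. Otherwise it declares an erasure.

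Suppose $v^n$ is sent. Any $\hat v^n$ within distance $n/\beta$ of another codeword has $\Delta(\hat v^n,v^n)\ge nT-n\Delta_{\max}/\beta$. The probability of receiving such a sequence is at most

$$|\mathcal V|^n\,2^{-n(\beta T-\Delta_{\max})}. \tag{6}$$

A rejection is mistaken for a confirmation with probability at most $2^{\ell-\beta^3\ell/2}$, which is smaller than (6) for large $\beta$. The symbol error probability of $v$ is at most $|\mathcal V|2^{-\beta}<1/\beta$. Hence the erasure probability tends to 0 as $n\to\infty$, uniformly over messages.

Repeat the code until a decision is released. Then $\overline\tau/n\to1$, and for large $n$ the error probability is at most four times (6). Also $\log M\ge n(R+1)-1\ge R\overline\tau$. The exponent is thus at least $\beta T-\Delta_{\max}-\log|\mathcal V|$, which exceeds $\beta(T-\epsilon/4)$ for large $\beta$. **QED**

## 3 The converse: relating codes and permutations

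We now show that any code nearly as good as that of Lemma 2 yields an action in which nearly every point passes.

The symmetric part of (3) makes $a$ essentially a contracting function of $u$. The antisymmetric part prevents this function from losing variance. Together they force it to be nearly linear and nearly orthogonal. The tags then force each site to copy variables from a few other sites, and the links force these copying maps to compose like the words of $\mathcal K$.

### 3.1 Mathematical preliminaries

In Lemmas 4 to 7, $N$ is any positive even integer and $\mathcal C\subseteq(\Omega\times\Xi)^N$ is any set with

$$|\mathcal C|\ge|\Omega|^N2^{-N/B}\qquad\text{and}\qquad d(x,x')\ge-N\quad\text{for all }x,x'\in\mathcal C. \tag{7}$$

We write $o_B(1)$ for a quantity bounded in absolute value by $c_1B^{-c_2}$. Here $c_2>0$ is an absolute constant and $c_1$ is computable from the data of Lemma 1. **Neither constant depends on $N$ or $\mathcal C$.** We put $o_B(N)=N\,o_B(1)$, and the constants in $O(\cdot)$ are likewise computable from the data of Lemma 1. We may assume that $B$ exceeds any threshold computable from these data. Matrix norms and inner products are those of Frobenius.

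The first step replaces the code by a function on the whole product space.

**Lemma 4** *There is a map $\omega\mapsto\xi(\omega)$ from $\Omega^N$ to $\Xi^N$ with the following property. Let $(\omega,\omega')$ have any joint distribution with uniform marginals. Let $u,a$ and $u',a'$ be the feature vectors of $(\omega,\xi(\omega))$ and $(\omega',\xi(\omega'))$. Then*

$$\mathbf E\left[\|a-a'\|^2-\|u-u'\|^2\right]\le o_B(N), \tag{8}$$

$$\mathbf E\left[a^TAa'-u^TAu'\right]=o_B(N). \tag{9}$$

From now on $\omega$ is uniform on $\Omega^N$, and $a$ is the feature vector of $\xi(\omega)$.

### 3.2 Bounds on the linear part of a code

Let $L=\mathbf E[au^T]$. Its rows and columns are indexed by pairs (site, feature). For a tag $k$, define

$$\hat a_{t,k}=\sum_sL_{(t,k),(s,k)}\,u_{s,k}.$$

A *probe* is a matrix $P$ of the form

$$u^TPu'=\sum_s\varepsilon_s\,u_{s,i}\,u'_{\pi(s),i'},$$

where $i,i'$ are features, $\pi$ is a permutation of the sites, and $\varepsilon_s=\pm1$. Each probe defines a weak coupling of $\omega$ and $\omega'$. Applying Lemma 4 to these couplings gives the following.

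**Lemma 5** *Uniformly over probes $P$,*

$$\langle P,\ L^TL-I\rangle=o_B(N). \tag{10}$$

*Moreover, for every tag $k$,*

$$\sum_t\mathbf E\left[(a_{t,k}-\hat a_{t,k})^2\right]=o_B(N). \tag{11}$$

### 3.3 Recovering the permutations

A $\pm1$ function that is nearly linear is close to one of its variables up to sign, as shown by Friedgut, Kalai and Naor [11]. We also need all the tags of one word to select the same site. Both facts follow here from a third-moment identity of the kind used in linearity testing [1].

**Lemma 6** *For all but $o_B(N)$ sites $t$, there are sites $\pi_w(t)$, $w\in\mathcal K$, and nonrandom signs such that, with probability $1-o_B(1)$,*

$$a_{t,k}=\pm u_{\pi_w(t),k}\qquad\text{for every }w\in\mathcal K\text{ and every tag }k\text{ of }w. \tag{12}$$

**Lemma 7** *There is an action on the $N$ sites in which all but $o_B(N)$ points pass.*

Choose $B$ even and large enough that the fraction of failing points in Lemma 7 is below $\lambda$. Lemma 1 then gives the central bound.

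**Theorem 2** *An even integer $B$ can be computed from the machine so that the following holds. If the machine does not halt, then for every even $N$, every $\mathcal C\subseteq(\Omega\times\Xi)^N$ with $d(x,x')\ge-N$ for all its pairs satisfies*

$$|\mathcal C|<|\Omega|^N2^{-N/B}.$$

For sequences of $n$ letters from $\mathcal X$, we have $N=B\Gamma n$ and the bound equals $2^{n(r-\Gamma)}$.

### 3.4 Lower bounding $P_e$

The next lemma combines Theorem 2 with the Singleton bound.

**Lemma 8** *If the machine does not halt, a code in $\mathcal V^n$ with $\Delta(v,v')\ge n(T-\epsilon)$ for all ordered pairs of distinct codewords has at most $Q\,2^{n(R_1+4-\Gamma)}$ words.*

**Theorem 3** *Let $Z\ge1$ be an integer and let $\Gamma\ge8+\log Z$. If the machine does not halt, then $E(R,FZ)\le\beta(T-\epsilon/2)$ for large $\beta$.*

The proof is in the appendix. Its idea is that many messages typically produce the same feedback sequence. The transmitter gets no warning when one of these messages is mistaken for another, so their codewords must be far apart in the distance $\Delta$.

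**Theorem 4** *Consider the problem of finding the reliability function, given a DMC with positive rational transition probabilities and an integer rate $R<C$. In each of the following settings, no algorithm computes it to within 1, and no algorithm produces a sequence of upper bounds converging to it.*

*(a) The feedback link is any fixed DMC, noiseless or noisy. This includes decision feedback alone.*

*(b) A number $\alpha<1$ is fixed. The link is noiseless, its alphabet size is part of the input, and both its capacity and $R$ are promised to be at least $\alpha C$.*

**Proof:** Take $\beta$ large and at least $12/\epsilon$. The bounds of Theorems 1 and 3 are then computable numbers that differ by at least 3.

For (a), let $Z$ be the input alphabet size of the link, and take $F=1$ and $\Gamma=8+\lceil\log Z\rceil$. The link can be ignored. It can also be simulated from a noiseless $Z$-ary link by using $U$ to generate its noise. The reliability function therefore lies between $E(R,1)$ and $E(R,Z)$.

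For (b), we may take $\alpha$ rational. Let $Z=1$ and $\Gamma=8$, and use an $F$-ary link. Since $\mathcal V$ does not depend on $F$, we can choose $F$ with $\log F\ge\alpha\log(2F|\mathcal V|)$. Then $R\ge\log F\ge\alpha C$.

In both cases, an approximation to within 1 would decide whether the machine halts. Convergent upper bounds would eventually certify that a non-halting machine does not halt. Running the machine alongside them would again decide the halting problem. **QED**

Increasing $\beta$ replaces the accuracy 1 by any other constant. Theorem 1 only repeats an error-and-erasure code, so the result also holds for the restricted class of retransmission schemes in [10].

## 4 Extension to Mismatched Decoding

### 4.1 The mismatch capacity

Let a DMC and a real matrix $d(y,x)$ be given. A mismatched decoder chooses a message whose codeword minimizes $\sum_td(y_t,x_t)$. The mismatch capacity is the supremum of the rates at which fixed-length block codes have vanishing error probability under this decoder. Our result holds whether ties count as errors or are broken in any other way.

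**Theorem 5** *No algorithm, given a finite alphabet and an integer matrix $d$, computes to within one bit the mismatch capacity of the noiseless channel on that alphabet. No algorithm produces a sequence of upper bounds converging to it.*

**Proof:** Use the alphabet $\mathcal X$ and the metric $d$ of Section 2.4, with $\Gamma=3$.

If the machine halts, the codes of Lemma 2 have rate $r$ and satisfy $d(x,x')>0=d(x,x)$ for $x'\ne x$. They are therefore decoded without error. Padding with a fixed letter handles the remaining block lengths, so the mismatch capacity is at least $r$.

Suppose the machine does not halt, and consider any code with $M$ messages and length $n$. A message with codeword $x$ can be decoded correctly only if $d(x,x')\ge0$ for every codeword $x'$. By Theorem 2, fewer than $2^{n(r-3)}$ distinct codewords have this property. The probabilities of correct decoding of messages sharing one codeword sum to at most 1. The overall probability of correct decoding is thus at most $2^{n(r-3)}/M$, and the mismatch capacity is at most $r-3$.

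The conclusion follows as in Theorem 4. **QED**

### 4.2 Discussion

Theorem 5 excludes every single-letter or finite-letter formula for the mismatch capacity that can be evaluated to a prescribed accuracy. In particular, no computable refinement of the converses in [14, 23] is tight for all channels and metrics. If the multi-letter bounds of [7] converge to the mismatch capacity, they do so at no computable rate.

The accuracy of one bit can be replaced by any constant by increasing $\Gamma$. Since the channel is noiseless, ideal feedback tells the transmitter nothing, and the theorem holds with feedback as well.

## 5 Conclusions

Burnashev's formula depends on the transmitter learning the receiver's tentative decision. When the feedback link is too small for this, some errors must be detected through the distance properties of the code. Theorems 1 and 3 show that optimizing these properties can encode an arbitrary computation, even when the link has nearly the forward capacity. Theorem 5 shows that a prescribed decoding metric makes the capacity itself uncomputable.

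The alphabets in our construction grow with the Turing machine. The results therefore rule out a general solution, but do not rule out one for a particular channel such as the binary symmetric channel. The proof also relies on a metric whose positive and negative terms cancel across positions. It does not settle the computability of the zero-error or zero-undetected-error capacity, where one position suffices to exclude a codeword.

## A Proofs

**Proof of Lemma 1:**

For each $w\in\mathcal K_0$, add three new generators $j(w,1),j(w,2),j(w,3)$. Let $\mathcal J$ be the set of new generators and put $\mathcal S=\mathcal S_0\cup\mathcal J$. Let $\mathcal K$ consist of all suffixes of the reduced words in $\mathcal K_0\cup\mathcal S$, including $e$.

A relation $\sim$ belongs to $\mathcal U$ if there is a set $K\in\mathcal D$ such that $w\sim e$ for each $w\in K$, and each $w\in\mathcal K_0\setminus K$ satisfies $w\sim j(w,i)$ for some $i$. This family is nonempty and closed under enlarging the relation.

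At a passing point $t$, the words of $K$ fix $t$. The other words of $\mathcal K_0$ move $t$, because every $\sigma_j$ does. Thus (2) holds at $t$, which proves the claim for non-halting machines.

If the machine halts, take an action satisfying (2) everywhere. For $w\in\mathcal K_0$, the graph with edges $\{t,\sigma_wt\}$, $\sigma_wt\ne t$, has degree at most 2. Its edges therefore split into three matchings. Take two copies of the action, with the same matchings in each. Complete each matching by pairing every unmatched point with its copy. This gives three involutions without fixed points, which we take as the $\sigma_{j(w,i)}$. Every point now passes. **QED**

**Proof of Lemma 2:**

Take the action of Lemma 1 on points $1,\dots,n_0$. Given any $\omega\in\Omega^{n_0}$, define $\xi_t$ by setting $p_w,q_w,c_{w,f}$ equal to the values of $p_w,q_w,c_f$ in $\omega_{\sigma_wt}$. There is one exception: if $f$ is the label of $j\in\mathcal J$ and $t>\sigma_jt$, negate $c_{j,f}$.

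If $\sigma_wt=\sigma_{w'}t$, then $w$ and $w'$ have the same name in $\xi_t$. Since $t$ passes, $\xi_t\in\Xi$.

We have $a=Ou$ for a fixed matrix $O$, which we now describe. On each tag, $O$ permutes the sites. For a pair $(g,w)$ and a point $t$, the first link at site $\sigma_w^{-1}t$ and the second link at site $t$ are the two numbers

$$\frac{c_f(\omega_t)\pm c_{f'}(\omega_{\sigma_gt})}{\sqrt2}.$$

For $j\in\mathcal J$ and $t<\sigma_jt$, the link of $j$ at sites $t$ and $\sigma_jt$ takes the two values $(c_f(\omega_{\sigma_jt})\pm c_f(\omega_t))/\sqrt2$. Thus, on the links, $O$ consists of disjoint orthogonal $2\times2$ blocks. It follows that $O$ is orthogonal and mixes only features of equal weight.

Let $N_0=2n_0$, and apply this construction separately to the odd sites and to the even sites. The resulting orthogonal matrix commutes with $A$, so the first two terms of (3) vanish. Products of this code give all multiples of $N_0$. **QED**

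**Proof of Lemma 3:**

Consider the $2^{nr}Q^{2n}$ sequences in $\mathcal V^n$ whose $\mathcal X$-part lies in the code of Lemma 2. On that code, $d$ is at least the number of differing letters. For a fixed $v$, by (4), the number of sequences $v'$ with $\Delta(v,v')<nT$ is at most

$$\sum_{v'}2^{\kappa(nT-\Delta(v,v'))}\le Q^n\left(1+\frac{Q-1}{Q}\right)^{2n}\left(1+|\mathcal X|2^{-\kappa}\right)^n\le(8Q)^n.$$

This count includes $v$ itself. Join two distinct sequences if their distance in either direction is below $nT$. The resulting graph has average degree at most $2(8Q)^n-2$. By Turán's theorem, it has an independent set of size at least

$$\frac{2^{nr}Q^{2n}}{2(8Q)^n}=2^{nR_1-1}.$$

**QED**

**Proof of Lemma 4:**

Let $x,x'\in\mathcal C$. The first term of (3) is antisymmetric and the other two are symmetric. Adding $d(x,x')\ge-N$ and $d(x',x)\ge-N$ gives

$$\|a-a'\|^2-\|u-u'\|^2\le2N/B. \tag{13}$$

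Using the same two inequalities separately, together with $\|u-u'\|^2\le4\nu N$, gives

$$\left|a^TAa'-u^TAu'\right|\le(4\nu+2)N/B. \tag{14}$$

Distinct elements of $\Xi$ differ in some tag. By (13), two members of $\mathcal C$ with the same $\omega$ differ in at most $N/(2B)$ sites. There are thus at most $2^{o_B(N)}$ members with a given $\omega$. By (7), the projection $\mathcal C_\Omega$ of $\mathcal C$ onto $\Omega^N$ has uniform probability at least $2^{-o_B(N)}$.

Let $h(\omega)$ be the Hamming distance from $\omega$ to $\mathcal C_\Omega$. The bounded-differences inequality gives

$$\mathbf P[h=0]\le\exp\left(-2(\mathbf E h)^2/N\right),$$

so $\mathbf Eh=o_B(N)$.

For each $\omega$, choose a member of $\mathcal C$ whose $\Omega$-part is nearest to $\omega$, and let $\xi(\omega)$ be its $\Xi$-part. Inequalities (13) and (14) then hold for $(\omega,\xi(\omega))$ and $(\omega',\xi(\omega'))$ with an additional error $O(h(\omega)+h(\omega'))$. Taking expectations proves (8) and (9). **QED**

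**Proof of Lemma 5:**

Given a probe $P$ and $|\delta|\le1$, let $(\omega,\omega')$ have density

$$\prod_s\left(1+\delta\,\varepsilon_s\,u_{s,i}\,u'_{\pi(s),i'}\right)$$

with respect to the uniform distribution. Both marginals are uniform. For real functions $\chi,\chi'$ on $\Omega^N$, expanding the product gives

$$\mathbf E_\delta[\chi(\omega)\chi'(\omega')]=\sum_{S\subseteq\{1,\dots,N\}}\delta^{|S|}\Big(\prod_{s\in S}\varepsilon_s\Big)\,\mathbf E\Big[\chi\prod_{s\in S}u_{s,i}\Big]\,\mathbf E\Big[\chi'\prod_{s\in S}u_{\pi(s),i'}\Big].$$

The monomials for distinct $S$ are orthonormal. By the Cauchy–Schwarz and Bessel inequalities, the terms with $|S|\ge2$ total at most $\delta^2\|\chi\|_2\|\chi'\|_2$ in absolute value.

Let $H$ be either $A$ or $I$. Each has one bounded nonzero entry per row, and $\mathbf E[uu^T]=I$. Therefore

$$\mathbf E_\delta\left[a^THa'-u^THu'\right]=\mathbf E_0\left[a^THa'-u^THu'\right]+\delta\langle P,L^THL-H\rangle+O(N\delta^2). \tag{15}$$

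Take $H=A$. By (9), both expectations in (15) are at most $\eta N$ in absolute value, for some positive $\eta=o_B(1)$. Choosing $\delta=\sqrt\eta$ gives

$$\langle P,L^TAL-A\rangle=o_B(N). \tag{16}$$

Let $L_{ki}$ be the $N\times N$ block of $L$ with row feature $k$ and column feature $i$. Put

$$\mu_{ki}=\|L_{ki}\|^2/N,\qquad \mu_k=\sum_i\mu_{ki}.$$

The block of $A$ for feature $k$ is $\gamma_kJ$, where $J$ is a fixed signed permutation matrix. Let $P$ be the probe equal to $J$ in block $(i,i)$. Then $\langle P,A\rangle=N\gamma_i$, while

$$\langle P,L^TAL\rangle=\sum_k\gamma_k\langle L_{ki}J,\,JL_{ki}\rangle\le N\sum_k\gamma_k\mu_{ki}.$$

Hence (16) implies

$$\sum_k\gamma_k\mu_{ki}\ge\gamma_i-o_B(1)\qquad\text{for each }i. \tag{17}$$

Let $V=\mathbf E\|a-\mathbf Ea\|^2/N$. Bessel's inequality gives $\sum_k\mu_k\le V$, and $\mu_k\le1$ for each tag $k$. Applying (8) to independent $\omega,\omega'$ gives $V\le\nu+o_B(1)$. On the other hand, summing (17) over $i$ yields

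$$\sum_k\mu_k+\sum_{k\text{ a tag}}(\gamma_k-1)\mu_k\ \ge\ \nu+\sum_{k\text{ a tag}}(\gamma_k-1)-o_B(1).$$

Since $\gamma_k\ge2$ for tags, all three upper bounds must be nearly tight:

$$\mu_k=1+o_B(1)\ \text{ for tags }k,\qquad \sum_k\mu_k=\nu+o_B(1),\qquad V=\nu+o_B(1). \tag{18}$$

By (18), the left side of (8) is $o_B(N)$ at $\delta=0$. By (15) with $H=I$, at general $\delta$ it equals

$$o_B(N)-2\delta\langle P,L^TL-I\rangle+O(N\delta^2).$$

Inequality (8) holds for both signs of $\delta$. Taking $|\delta|$ to be the square root of the $o_B(1)$ error, as before, proves (10).

Apply (10) to the probe equal to the identity in block $(i,i)$. This gives $\sum_k\mu_{ki}=1+o_B(1)$. Since all links have weight 1, (18) gives $\sum_k\gamma_k^2\mu_k=\sum_k\gamma_k^2+o_B(1)$. Combining these with (17),

$$\sum_{k,i}\mu_{ki}(\gamma_k-\gamma_i)^2=2\sum_i\gamma_i^2-2\sum_i\gamma_i\sum_k\gamma_k\mu_{ki}+o_B(1)\le o_B(1).$$

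The weight of a tag $k$ differs by at least 1 from every other weight. Therefore $\mu_{kk}=\mu_k-o_B(1)=1-o_B(1)$. Finally, $\hat a_{t,k}$ is an orthogonal projection of the $\pm1$ variable $a_{t,k}$. The left side of (11) thus equals $N(1-\mu_{kk})=o_B(N)$. **QED**

**Proof of Lemma 6:**

By (11) and Markov's inequality, all but $o_B(N)$ sites $t$ satisfy $\|a_{t,k}-\hat a_{t,k}\|_2=o_B(1)$ for every tag $k$. Fix such a site, a word $w$, and $f\in\mathcal F\cup\{0\}$.

Let $k_1,k_2,k_3$ be the tags $q_w$, $p_wc_f$ and $p_wq_wc_f$. Their product is identically 1, under both $\phi$ and $\psi$. Write $\hat a_{t,k_i}=\sum_s l^{(i)}_su_{s,k_i}$. Bessel's inequality gives $\|l^{(i)}\|\le1$, so these sums of independent signs have fourth moments at most 3. Replacing the three factors one at a time,

$$1-o_B(1)\le\mathbf E\left[\hat a_{t,k_1}\hat a_{t,k_2}\hat a_{t,k_3}\right]=\sum_sl^{(1)}_sl^{(2)}_sl^{(3)}_s. \tag{19}$$

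The equality holds because any term involving more than one site contains some site exactly once, and so has mean zero.

The sum in (19) is at most $\max_s|l^{(1)}_s|$. Hence one entry of $l^{(1)}$ has absolute value $1-o_B(1)$, and the remaining entries have total norm $o_B(1)$. Call the position of this entry $\pi_w(t)$. It does not depend on $f$, since $k_1$ does not.

By (19), $l^{(2)}$ and $l^{(3)}$ also have entries of absolute value $1-o_B(1)$ at this position. Each $a_{t,k_i}$ is therefore within $o_B(1)$ of $\pm u_{\pi_w(t),k_i}$ in mean square. Both variables take values $\pm1$, so they agree with probability $1-o_B(1)$. A union bound over the tags gives (12). **QED**

**Proof of Lemma 7:**

Call the sites of Lemma 6 *regular*. The variable $c_{w,f}$ is the product of the tags $p_wc_{w,0}$ and $p_wc_{w,f}$. At a regular site, (12) therefore gives, with probability $1-o_B(1)$ and with nonrandom signs,

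$$c_{w,f}(\xi_t)=\pm\,c_f(\omega_{\pi_w(t)})\qquad\text{for all }w\text{ and }f. \tag{20}$$

Substituting (12) and (20) into the table of features expresses $a_t$ as a fixed linear function $\Lambda_tu$, with probability $1-o_B(1)$. At the other sites, choose the $\pi_w(t)$ and the signs arbitrarily, and define $\Lambda_t$ by the same substitution. Let $\Lambda$ be the matrix with row blocks $\Lambda_t$.

Let $L_t$ be the corresponding row block of $L$. Bessel's inequality gives $\|L_t-\Lambda_t\|^2\le\mathbf E\|a_t-\Lambda_tu\|^2$. This is $o_B(1)$ at regular sites and $O(1)$ elsewhere, so $\|L-\Lambda\|^2=o_B(N)$. Both matrices have squared norm $O(N)$, and probes have operator norm 1. Hence (10) implies

$$\langle P,\Lambda^T\Lambda-I\rangle=o_B(N)\qquad\text{for every probe }P. \tag{21}$$

Using diagonal probes with suitable signs, we obtain in particular

$$\sum_s\left|(\Lambda^T\Lambda)_{(s,i),(s,i)}-1\right|=o_B(N)\qquad\text{for every feature }i. \tag{22}$$

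*The maps $\pi_w$ are nearly permutations.* For the feature $q_w$, the diagonal entry in (22) is $|\pi_w^{-1}(s)|$. Changing $\pi_w$ at $o_B(N)$ sites therefore makes it a permutation. Make these changes, cease to call the altered sites regular, and update $\Lambda$. Equations (21) and (22) still hold. Define an action by $\sigma_g=\pi_g\pi_e^{-1}$ for $g\in\mathcal S$.

*The permutations compose correctly.* Consider a pair $(g,w)$ with labels $f,f'$. The column features $c_f$ and $c_{f'}$ occur only in the two links of this pair. The corresponding off-diagonal block of $\Lambda^T\Lambda$ is thus $(P_1+P_2)/2$. Here $P_1$ and $P_2$ are signed permutation matrices for $\pi_{gw}\pi_w^{-1}$ and $\pi_g\pi_e^{-1}$, respectively.

Using $P_1$ as the probe in this block, (21) gives $\langle P_1,P_1+P_2\rangle=o_B(N)$. Each row contributes a nonnegative amount to this inner product, and contributes 1 if the two permutations differ there. Hence $\pi_{gw}=\sigma_g\pi_w$ outside $o_B(N)$ sites. Equivalently, $\pi_w=\sigma_g^{-1}\pi_{gw}$ outside those sites. Since $\mathcal K$ is closed under taking suffixes, induction on word length gives

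$$\pi_w(t)=\sigma_w\pi_e(t)\qquad\text{for all }w\in\mathcal K, \tag{23}$$

for all but $o_B(N)$ sites $t$.

*The generators in $\mathcal J$ move nearly every point.* Let $f$ be the label of $j\in\mathcal J$. If $\pi_e(t)=\pi_j(t)=s$, then column $(s,c_f)$ of $\Lambda$ can be nonzero only in the link of $j$ at site $t$. That entry is $0$ or $\pm\sqrt2$, so the site $s$ contributes 1 to (22). Thus $\sigma_j$ has only $o_B(N)$ fixed points.

*The equality relation is allowed.* Fix a regular site $t$. If $\pi_w(t)\ne\pi_{w'}(t)$, the names given by the right side of (20) are independent and uniform. They coincide with probability at most $|\mathcal K|^{-2}$. There are fewer than $|\mathcal K|^2/2$ unordered pairs of words. Hence, with probability at least $\tfrac12-o_B(1)>0$, equation (20) holds and no such coincidence occurs.

For such an $\omega$, equal names in $\xi_t$ imply equal sites $\pi_w(t)$. Since $\xi_t\in\Xi$ and $\mathcal U$ is closed under enlargement, the relation $\{(w,w'):\pi_w(t)=\pi_{w'}(t)\}$ is in $\mathcal U$.

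Combining this with (23) and the bound on fixed points, the point $\pi_e(t)$ passes for all but $o_B(N)$ values of $t$. **QED**

**Proof of Lemma 8:**

Split the code into at most $Q^n$ classes according to the sequence of symbols $h_1$. Within a class, each pair of letters satisfies $\Delta\le T+d$, because $T+d\ge1$. The $\mathcal X$-parts of the words in a class therefore satisfy

$$d(x,x')\ge-n\epsilon\ge-N.$$

By Theorem 2, they take at most $2^{n(r-\Gamma)}$ values.

Now fix the $\mathcal X$-part as well. The distance $\Delta$ is then $T$ times the Hamming distance between the sequences of symbols $h_2$. Two distinct such sequences agree in at most $n\epsilon/T$ positions. The Singleton bound allows at most $Q^{1+n\epsilon/T}=Q\,2^n$ of them.

The code thus has at most $Q^{n+1}2^{n(r-\Gamma+1)}=Q\,2^{n(R_1+4-\Gamma)}$ words. **QED**

**Proof of the Converse, Theorem 3:**

Suppose the theorem is false. Then there are codes with feedback alphabet size $FZ$ and arbitrarily large $\overline\tau$ such that

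$$\log M\ge R\overline\tau,\qquad P_e\le2^{-\beta(T-\epsilon/2)\overline\tau}.$$

Let $n=\lceil(1+1/\beta)\overline\tau\rceil$. Write $P_m(y^n)$ for the probability of $y^n$ given message $m$ and the value of $U$. Call $(m,y^n)$ *good* if

1. the receiver has decoded $m$ by time $n$;
2. $P_m(y^n)\ge2^{-n}$;
3. $\sum_{m'\ne m}P_{m'}(y^n)\le2^nP_e$.

By Markov's inequality, $(\theta,Y^n)$ satisfies the first condition with probability at least $1/(\beta+1)-P_e$.

For large $\beta$, every row of $W$ has entropy at most $1/2$. The terms $-\log W(Y_t|X_t)$ are bounded, and each has conditional mean at most $1/2$ given the past. The second condition therefore holds with probability tending to 1 as $n\to\infty$.

For the third condition, note that

$$\mathbf E\left[\mathbb I_{\{\theta\text{ is decoded by time }n\}}\,\frac{\sum_{m'\ne\theta}P_{m'}(Y^n)}{P_\theta(Y^n)}\right]\le P_e,$$

since the left side is the probability of a wrong decision by time $n$. As $P_\theta(Y^n)\le1$, the first condition holds while the third fails with probability at most $2^{-n}$.

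For large $\overline\tau$, then, $(\theta,Y^n)$ is good with probability at least $1/(2\beta)$. Fix a value of $U$ for which this remains true. At least $M/(2\beta)$ messages $m$ have a good output sequence $y_m$.

Each such pair $(m,y_m)$ determines a feedback sequence and an input sequence $(v_m,z_m,b_m)$. By the pigeonhole principle, some set $\mathcal M'$ of these messages shares one feedback sequence and one sequence $b_m$, and

$$|\mathcal M'|\ge\frac{M}{2\beta\,(2FZ)^n}. \tag{24}$$

Let $m\ne m'$ be in $\mathcal M'$. If $m'$ is sent and $y_m$ is received, the feedback is the common sequence. The inputs are therefore $(v_{m'},z_{m'},b_{m'})$. We bound the three factors of $P_{m'}(y_m)$ in turn.

The factor for $b$ is the same as in $P_m(y_m)$, so it is at least $2^{-n}$. The factor for $z$ is at least $(\beta F)^{-n}$. By the second condition, the component $\hat v_m$ of $y_m$ differs from $v_m$ in at most $n/\beta$ positions. A symbol $v$ is received correctly with probability at least $1/2$, so the factor for $v$ is at least

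$$2^{-n-\beta\Delta(\hat v_m,v_{m'})}\ge2^{-n-n\Delta_{\max}-\beta\Delta(v_m,v_{m'})}.$$

Comparing the product of these bounds with the third condition gives

$$\Delta(v_m,v_{m'})\ge(T-\epsilon/2)\,\overline\tau-\frac n\beta\left(3+\Delta_{\max}+\log(\beta F)\right).$$

For large $\beta$, and then all large $\overline\tau$, the right side is at least $n(T-\epsilon)>0$. The sequences $v_m$, $m\in\mathcal M'$, are thus distinct and satisfy the hypothesis of Lemma 8.

Combining that lemma with (24) and letting $\overline\tau\to\infty$,

$$R\le(1+1/\beta)\left(R_1+5-\Gamma+\log(FZ)\right)\le(1+1/\beta)(R-1),$$

where the last step uses (5) and $\Gamma\ge8+\log Z$. This is impossible for $\beta\ge R$. **QED**

## References

[1] M. Bellare, D. Coppersmith, J. Håstad, M. Kiwi, and M. Sudan. Linearity testing in characteristic two. *IEEE Trans. Inform. Theory*, 42(6):1781–1795, 1996.

[2] H. Boche and C. Deppe. Computability of the channel reliability function and related bounds. arXiv:2101.09754, 2021.

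[3] L. Bowen, M. Chapman, A. Lubotzky, and T. Vidick. The Aldous–Lyons conjecture I: Subgroup tests. arXiv:2408.00110, 2024.

[4] L. Bowen, M. Chapman, and T. Vidick. The Aldous–Lyons conjecture II: Undecidability. arXiv:2501.00173, 2025.

[5] M. V. Burnashev. Data transmission over a discrete channel with feedback, random transmission time. *Problemy Peredachi Informatsii*, 12(4):10–30, 1976.

[6] I. Csiszár and J. Körner. Graph decomposition: A new key to coding theorems. *IEEE Trans. Inform. Theory*, 27(1):5–12, 1981.

[7] I. Csiszár and P. Narayan. Channel capacity for a given decoding metric. *IEEE Trans. Inform. Theory*, 41(1):35–43, 1995.

[8] S. C. Draper and A. Sahai. Variable-length channel coding with noisy feedback. *European Trans. Telecommunications*, 19(4):355–370, 2008.

[9] D. Elkouss and D. Pérez-García. Memory effects can make the transmission capability of a communication channel uncomputable. *Nature Communications*, 9:1149, 2018.

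[10] G. D. Forney, Jr. Exponential error bounds for erasure, list, and decision feedback schemes. *IEEE Trans. Inform. Theory*, 14(2):206–220, 1968.

[11] E. Friedgut, G. Kalai, and A. Naor. Boolean functions whose Fourier transform is concentrated on the first two levels. *Advances in Applied Mathematics*, 29(3):427–437, 2002.

[12] J. Y. N. Hui. *Fundamental Issues of Multiple Accessing*. Ph.D. thesis, MIT, 1983.

[13] Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen. MIP\* = RE. arXiv:2001.04383, 2020.

[14] E. Asadi Kangarshahi and A. Guillén i Fàbregas. A single-letter upper bound to the mismatch capacity. *IEEE Trans. Inform. Theory*, 67(4):2013–2033, 2021.

[15] A. Lapidoth. Mismatched decoding and the multiple-access channel. *IEEE Trans. Inform. Theory*, 42(5):1439–1452, 1996.

[16] C. T. Li. Undecidability of network coding, conditional information inequalities, and conditional independence implication. arXiv:2205.11461, 2022.

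[17] A. Majumdar. Shannon meets Gödel–Tarski–Löb: Undecidability of Shannon feedback capacity for finite-state channels. arXiv:2603.17317, 2026.

[18] B. Nakiboğlu and R. G. Gallager. Error exponents for variable-length block codes with feedback and cost constraints. *IEEE Trans. Inform. Theory*, 54(3):945–963, 2008.

[19] Y. Polyanskiy, H. V. Poor, and S. Verdú. Feedback in the non-asymptotic regime. *IEEE Trans. Inform. Theory*, 57(8):4903–4925, 2011.

[20] A. Sahai and T. Şimşek. On the variable-delay reliability function of discrete memoryless channels with access to noisy feedback. In *IEEE Information Theory Workshop*, San Antonio, 2004.

[21] J. Scarlett, A. Guillén i Fàbregas, A. Somekh-Baruch, and A. Martinez. Information-theoretic foundations of mismatched decoding. *Foundations and Trends in Communications and Information Theory*, 17(2–3), 2020.

[22] C. E. Shannon. The zero error capacity of a noisy channel. *IRE Trans. Inform. Theory*, 2(3):8–19, 1956.

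[23] A. Somekh-Baruch. A single-letter upper bound on the mismatch capacity via multicast transmission. *IEEE Trans. Inform. Theory*, 68(5), 2022.

[24] İ. E. Telatar and R. G. Gallager. New exponential upper bounds to error and erasure probabilities. In *IEEE International Symposium on Information Theory*, Trondheim, 1994.

[25] H. Yamamoto and K. Itoh. Asymptotic performance of a modified Schalkwijk–Barron scheme for channels with noiseless feedback. *IEEE Trans. Inform. Theory*, 25(6):729–733, 1979.
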